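\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{assum}[theo]{Assumption}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The spectral gap of configuration networks\\ and ranking without damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves the square root bound on the second eigenvalue of configuration models with general degrees. Consider the non-backtracking matrix of the undirected model with degrees $d_v\ge2$, and let $\mu=\sum d_v(d_v-1)/\sum d_v$. If $\max d_v^2=o(\sum d_v^2)$, then with high probability one eigenvalue equals $(1+o(1))\mu$ and all the others have modulus at most
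$$(1+o(1))\sqrt{\mu}.$$
For constant degrees this is Friedman's theorem, of which we obtain a short proof. Without the condition on the maximum, the second eigenvalue is still $O(\sqrt\mu)$ in probability. We also prove a version for the weighted directed model, which covers the Google matrix with arbitrarily heavy-tailed degrees. As an application, the eigenvector centrality and the non-backtracking centrality of a randomly chosen node converge to limits given by a stochastic fixed-point equation. The first satisfies the power law hypothesis when in- and out-degrees are independent, and the second violates it.

\vspace{3mm}
\noindent{\em Keywords:} ranking algorithms, configuration model, spectral gap, non-backtracking matrix, characteristic polynomial, stochastic fixed-point equations, power laws.
\end{abstract}

\section{Introduction}

A spectral ranking scores the nodes of a network by the dominant eigenvector of a matrix built from its edges. The best known example is PageRank. Chen, Litvak and Olvera-Cravioto \cite{CLO} showed that, on the directed configuration model, the PageRank of a random node converges to a limit described by a stochastic fixed-point equation (SFPE). They deduced the {\em power law hypothesis}, according to which the scores inherit the tail exponent of the in-degrees. Their theorem has since been extended to correlated degrees \cite{OC}, to locally convergent graphs \cite{GHL}, and to the largest scores \cite{CCPQ}.

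The first step in \cite{CLO} replaces the ranking by finitely many matrix iterations, which is possible on any graph because of the damping factor. Eigenvector centrality has no damping factor. Neither has non-backtracking centrality, the version designed for undirected networks with hubs \cite{MZN}. For these rankings the graph itself must supply a gap between the first eigenvalue $\lambda_1$ and the second eigenvalue $\lambda_2$. If $\mu$ denotes the mean number of ways to continue a walk after crossing an edge, the expected answer is
\begin{equation}\label{eq:goal}
\lambda_1\approx\mu,\qquad |\lambda_2|\le(1+o(1))\sqrt\mu .
\end{equation}
This was predicted for general degree distributions in \cite{Krz} for the non-backtracking matrix, and in \cite{NM} for directed graphs. In the undirected case it is an asymptotic form of the Ramanujan property for irregular graphs, that is, of the Riemann hypothesis for the Ihara zeta function; see \cite{BLM}.

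Even for regular graphs, \eqref{eq:goal} is a deep statement. It is equivalent to Alon's conjecture, proved by Friedman \cite{Fri}, with later proofs and refinements in \cite{Bor,CGTV,HMY}. Bordenave, Lelarge and Massouli\'e \cite{BLM} proved \eqref{eq:goal} for Erd\H{o}s--R\'enyi graphs, and \cite{GLM,SM} treat other graphs with independent edges under homogeneity conditions on the edge probabilities. For the undirected configuration model with bounded degrees, $\lambda_1$ was found in \cite{LWY}. For the directed model with bounded degrees, Coste \cite{Cos1} bounded the second eigenvalue of the transition matrix from above. Bordenave and Zhu \cite{BZ} recently gave a lower bound for that matrix. To our knowledge, the upper bound in \eqref{eq:goal} was open for configuration models with power law degrees, which are the ones that motivate \cite{CLO}.

We prove \eqref{eq:goal} for every undirected degree sequence with $d_v\ge2$ in which no single node carries a fixed share of $\sum d_v^2$. No moment bound and no limiting degree distribution are needed, and $\mu$ may diverge at any rate. We then treat the weighted directed model, and carry out the program of \cite{CLO} for the two undamped rankings.

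\section{Overview of the paper}

\subsection{An overview of the main results}

The main result is Theorem~\ref{T.Main}, for the undirected model. Besides \eqref{eq:goal}, it contains the inequality
$$P\left(|\lambda_1-\mu|+|\lambda_2|>x\sqrt\mu\right)\le H/x^2,$$
with an absolute constant $H$, for every degree sequence with $d_v\ge2$.

Theorem~\ref{T.Directed} is the directed version. It includes the matrices of \cite{CLO}, with weights of either sign. For PageRank with damping factor $c$ and out-degrees at least $\delta\ge2$, it shows that the nontrivial eigenvalues of the Google matrix have modulus at most $c/\sqrt\delta+o(1)$. The only further assumption is that no node receives a positive fraction of all edges.

Theorem~\ref{T.Rank} gives the limiting distribution of the undamped ranks, and Corollary~\ref{C.Tail} gives its tail. Our results on $\lambda_2$ are upper bounds. The bound in \eqref{eq:goal} is attained by regular graphs, but we do not prove a matching lower bound for general degrees.

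\subsection{Methodology}

We study the zeros of $f(z)=\det(I-zB)$, where $B$ is the matrix of interest. This strategy is due to Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}, and was applied to sparse directed models in \cite{Cos2,CLZ}. For undirected regular graphs, Mohanty and Rajaraman \cite{MR} used the second moment of a characteristic polynomial to obtain Friedman's bound up to a constant factor. Our proof has three steps.

\begin{enumerate}
\item {\em Second moment} (Section~\ref{S.Moment}). We bound $E|f(z)|^2$ in the whole disc $|z|<\mu^{-1/2}$. In the undirected model we write this moment exactly as a Gaussian integral in eight dimensions. The main new ingredient, Lemma~\ref{L.Key}, bounds the integrand by a quantity that depends on the degrees only through $\mu$.
\item {\em Location of the zeros} (Section~\ref{S.Gap}). Step 1 makes $f$, suitably normalized, a tight sequence of holomorphic functions. Walks of {\em fixed} length then suffice to show that every limit has at most one zero.
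\item {\em Finitely many iterations} (Section~\ref{S.Rank}). The same second moment computation controls the resolvent. It follows that the power method converges while the neighborhood of a node is still close to a branching tree.
\end{enumerate}
Three technical lemmas are proved in Section~\ref{S.Proofs}.

\section{Configuration models and their spectral rankings}

In the {\em directed} model, node $v\in\{1,\dots,n\}$ has $N_v$ inbound stubs, $D_v$ outbound stubs and a real weight $C_v$. We have $m=\sum N_v=\sum D_v$, and a uniform bijection pairs the outbound stubs with the inbound ones.

In the {\em undirected} model, node $v$ has $d_v$ stubs, $m=\sum d_v$ is even, and the stubs are paired by a uniform perfect matching. Each stub counts as both inbound and outbound, so that $N_v=D_v=d_v$. In this model we take $C_v=1$ and assume $d_v\ge2$. Nodes of smaller degree are discussed in Section~\ref{S.Examples}.

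Loops and multiple edges are kept. The degrees and weights are deterministic and may depend on $n$. Random sequences are covered by conditioning.

A {\em passage} at $v$ is an ordered pair $(h,e)$ of distinct stubs of $v$, with $h$ inbound and $e$ outbound. The number $K_v$ of passages at $v$ is $N_vD_v$ in the directed model and $d_v(d_v-1)$ in the undirected one. Define two $m\times m$ matrices by setting $\Pi_{eh}=1$ if $e$ is paired with $h$, and $M_{he}=C_v$ if $(h,e)$ is a passage at $v$, all other entries being zero. Put
$$B=\Pi M,\qquad f(z)=\det(I-zB),\qquad \mu_n=\frac1m\sum_vK_vC_v,\qquad \rho_n^2=\frac1m\sum_vK_vC_v^2 .$$
In the undirected model $B$ is the non-backtracking matrix, and $\rho_n^2=\mu_n\ge1$. In the directed model $B$ has the same nonzero eigenvalues as the matrix $(C_vA_{vw})$ of \cite{CLO}, where $A_{vw}$ counts the edges from $v$ to $w$. We list the eigenvalues of $B$ with multiplicity as $|\lambda_1|\ge|\lambda_2|\ge\cdots$, with $\lambda_1\ge0$ when the weights are nonnegative. We write $\one$ for the column vector of ones and $\bu=\one/\sqrt m$.

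A {\em walk} is a sequence of oriented edges in which consecutive edges are joined by a passage. Let $X_k(v)$ be the number of walks with $k$ edges that end at $v$. If $C_v\equiv1$ and $|\lambda_2|<\lambda_1$, the {\em rank} of $v$ is
\begin{equation}\label{eq:rank}
R_v=\lim_{k\to\infty}\frac{X_k(v)}{n^{-1}\sum_wX_k(w)} .
\end{equation}
If $|\lambda_2|=\lambda_1$ we set $R_v=1$. This rank is eigenvector centrality in the directed model and non-backtracking centrality in the undirected one, scaled to have mean one.

For an undirected multigraph we use two classical identities \cite{Bass,ST}. Let $A$ be the adjacency matrix, with loops counted twice, and let $A_k(v,w)$ count the walks with $k$ edges from $v$ to $w$. For small $z$,
\begin{equation}\label{eq:Ihara}
f(z)=(1-z^2)^{m/2}\det(I+T),\qquad\sum_{k\ge0}A_kz^k=(I+T)^{-1},\qquad T=\frac{z^2\operatorname{diag}(d_v)-zA}{1-z^2}.
\end{equation}

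\section{The second moment of the characteristic polynomial}\label{S.Moment}

\subsection{The directed model}

The following bound holds for an arbitrary matrix. It rests on the irreducibility of the exterior powers of the standard representation, which Hall, Puder and Sawin \cite{HPS} used to compute expected characteristic polynomials. Let $Q=I-\bu\bu^T$.

\begin{prop}\label{P.Directed}
Let $\Pi$ be a uniform permutation matrix of size $m\ge2$, and let $T$ be a complex $m\times m$ matrix. Set $\tau=\bu^TT\bu$, ${\bf x}=QT\bu$, ${\bf y}=QT^T\bu$ and $\sigma^2=\|QTQ\|_{HS}^2/(m-1)$. Then
$$E|\det(I-\Pi T)|^2\le2\sum_{k\ge0}\sigma^{2k}\left(|1-\tau|^2+\frac{2(k+1)^2}{m}\|{\bf x}\|_2^2\|{\bf y}\|_2^2\right).$$
\end{prop}

\begin{proof}
By continuity we may assume $\tau\neq1$. Let $\Pi_0$ and $T_0$ be the compressions of $\Pi$ and $T$ to $\bu^\perp$. Taking a Schur complement gives
$$\det(I-\Pi T)=(1-\tau)\sum_{k=0}^{m-1}(-1)^k\Tr(\Lambda^k\Pi_0\,\Lambda^kT_1),\qquad T_1=T_0+\frac{{\bf x}{\bf y}^T}{1-\tau}.$$
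The spaces $\Lambda^k(\bu^\perp)$, $0\le k\le m-1$, are inequivalent irreducible representations of the symmetric group. By Schur orthogonality,
$$E|\det(I-\Pi T)|^2=|1-\tau|^2\sum_{k}\|\Lambda^kT_1\|_{HS}^2\Big/\binom{m-1}{k}.$$
The operator $(1-\tau)(\Lambda^kT_1-\Lambda^kT_0)$ is contraction with ${\bf y}$, followed by $\Lambda^{k-1}T_0$, followed by exterior multiplication by ${\bf x}$. Its Hilbert--Schmidt norm is therefore at most $\|{\bf x}\|_2\|{\bf y}\|_2\|\Lambda^{k-1}T_0\|_{HS}$. Maclaurin's inequality for the squared singular values gives $\|\Lambda^kT_0\|_{HS}^2\le\binom{m-1}{k}\sigma^{2k}$. Finally, $\binom{m-1}{k-1}/\binom{m-1}{k}=k/(m-k)\le2k^2/m$.
\end{proof}

\subsection{The undirected model: an integral in eight dimensions}\label{S.Integral}

The rest of this section proves the following estimate.

\begin{prop}\label{P.Undirected}
For each $\theta<1$ there is a constant $H_\theta$ such that, for every undirected degree sequence with $d_v\ge2$ and every $z\in\mathbb C$ with $\mu_n|z|^2\le\theta$,
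$$E|f(z)|^2\le H_\theta\,(1+\mu_n|z|)^2 .$$
\end{prop}

We first write $f$ as a product over edges, in the spirit of the loop calculus of \cite{CC}. We then decouple the edges with Gaussian variables, as in the supersymmetric approach to sparse matrices \cite{MF}. Both steps are finite algebraic identities.

Attach to each node four anticommuting generators $\phi_v,\bar\phi_v,\chi_v,\bar\chi_v$, and set
$$\pi_v=\bar\phi_v\phi_v,\qquad p_v=1-\pi_v,\qquad \omega_{vw}=\bar\phi_v\phi_w+\bar\phi_w\phi_v .$$
Primes denote the same expressions with $\chi$ in place of $\phi$. Let $\langle\cdot\rangle$ be the linear functional that equals $1$ on every product of distinct $\pi$'s and $\pi'$'s, including the empty product, and vanishes on monomials that are not of this form up to sign. It factorizes over nodes and over the two families of generators. For any matrix $T$, the value $\langle\exp\sum T_{vw}\bar\phi_v\phi_w\rangle$ is the sum of the principal minors of $T$, which is $\det(I+T)$.

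For the matrix $T$ in \eqref{eq:Ihara}, the exponent is a sum over edges. If $v\ne w$, then $\pi_v^2=\pi_v\omega_{vw}=0$ and $\omega_{vw}^2=-2\pi_v\pi_w$. Hence
$$(1-z^2)\exp\left(\frac{z^2(\pi_v+\pi_w)-z\omega_{vw}}{1-z^2}\right)=1-z^2p_vp_w-z\omega_{vw}=:\Gamma_z(v,w).$$
Substituting the generators of $v$ for those of $w$ gives the same identity for a loop. Thus \eqref{eq:Ihara} and differentiation of $\det(I+T)$ in one entry yield
\begin{equation}\label{eq:product}
f(z)=\Big\langle\prod_{\rm edges}\Gamma_z\Big\rangle,\qquad f(z)\sum_kA_k(v,w)z^k=\Big\langle\bar\phi_v\phi_w\prod_{\rm edges}\Gamma_z\Big\rangle .
\end{equation}

In particular $|f(z)|^2=\langle\prod\Gamma_z\Gamma'_{\bar z}\rangle$. We split $\Gamma_z\Gamma'_{\bar z}=\Gamma^0+\Gamma^1$, where
\begin{align*}
\Gamma^0(v,w)&=(1-z^2p_vp_w)(1-\bar z^2p'_vp'_w)+|z|^2\omega_{vw}\omega'_{vw},\\
\Gamma^1(v,w)&=\sum_{j=1}^4\zeta_j\big(x_j(v)y_j(w)+x_j(w)y_j(v)\big),
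\end{align*}
and the four triples $(x_j,y_j,\zeta_j)$ are
$$(\bar\phi,\phi,-z),\qquad(\bar\chi,\chi,-\bar z),\qquad(\bar\phi p',\phi p',z\bar z^2),\qquad(\bar\chi p,\chi p,\bar zz^2).$$

The kernel $\Gamma^0$ is a covariance. Let $g=(g_0,\dots,g_7)$ be a standard real Gaussian vector, put $\gamma_1=(g_4+ig_5)/\sqrt2$ and $\gamma_2=(g_6+ig_7)/\sqrt2$, and define
\begin{equation}\label{eq:F}
\begin{split}
F&=g_0+izg_1p+i\bar zg_2p'+|z|^2g_3pp'+G,\\
G&=|z|\big(\gamma_1\phi\chi-\bar\gamma_1\bar\phi\bar\chi+\gamma_2\phi\bar\chi+\bar\gamma_2\bar\phi\chi\big).
\end{split}
\end{equation}
Let $F_v$ be this element written in the generators of $v$, with the same $g$ for all nodes. Since
$$\omega_{vw}\omega'_{vw}=-(\phi\chi)_v(\bar\phi\bar\chi)_w-(\bar\phi\bar\chi)_v(\phi\chi)_w+(\phi\bar\chi)_v(\bar\phi\chi)_w+(\bar\phi\chi)_v(\phi\bar\chi)_w,$$
we have $E[F_vF_w]=\Gamma^0(v,w)$.

Now sum $\prod(\Gamma^0+\Gamma^1)$ over all $(m-1)!!$ matchings and expand. An edge that takes a term of $\Gamma^1$ has a color $j$, an $x$-end and a $y$-end. Fix the $x$-ends and the $y$-ends of color $j$. Since $x_j$ and $y_j$ are odd, permuting the way these ends are matched multiplies the term by the sign of the permutation. So the terms in which some color occurs more than once cancel. The $F_v$ commute, so Wick's formula sums the $\Gamma^0$ factors over all matchings of the remaining stubs.

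To state the outcome, define a {\em marking} to be a set $J\subseteq\{1,2,3,4\}$ together with a placement of the marks $x_j,y_j$, $j\in J$, on $2|J|$ distinct stubs. Let $j_v$ be the number of marked stubs of $v$, and let $Y_v$ be the product of the marks at $v$. We have shown that
\begin{equation}\label{eq:exact}
E|f(z)|^2=\sum_{\rm markings}\pm\Big(\prod_{j\in J}\zeta_j\Big)V,\qquad V=\frac1{(m-1)!!}\,E\Big[\prod_v\big\langle Y_vF_v^{\,d_v-j_v}\big\rangle\Big].
\end{equation}
The same expansion holds when further generators are inserted in the bracket, as in \eqref{eq:product}. We regard these as {\em extra marks}, which enter $Y_v$ but occupy no stub. In all cases $V=0$ unless each node has an even number of marks.

\subsection{Bounding the integrand}

For a complex matrix $\Phi=\left(\begin{smallmatrix}a&b_2\\ b_1&c\end{smallmatrix}\right)$, put $s=b_1+b_2+c$, $S=a+s$ and $q=b_1b_2+cs$. For $d\ge2$ define
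$$P_d(\Phi)=S^d-dS^{d-1}s+d(d-1)S^{d-2}q .$$
These polynomials are the factors of the unmarked nodes. To see this, let $\beta_1=izg_1$ and $\beta_2=i\bar zg_2$, and note that
$$G\pi=G\pi'=0,\qquad G^2=2\Delta\pi\pi',\qquad \Delta=|z|^2(g_4^2+\dots+g_7^2)/2 .$$
Define $\Phi=\Phi(g)$ by $a=g_0$, $c=|z|^2g_3$, $b_1+b_2=\beta_1+\beta_2$ and $b_1b_2=\beta_1\beta_2+\Delta$. Then $F=S+U$, where
$$U=-(\beta_1+c)\pi-(\beta_2+c)\pi'+c\pi\pi'+G,\qquad \langle U\rangle=-s,\qquad U^2=2q\pi\pi',\qquad U^3=0 .$$
Hence $\langle F^d\rangle=P_d(\Phi)$. Also $(b_1-b_2)^2=(\beta_1-\beta_2)^2-4\Delta$, so the parallelogram law gives
\begin{equation}\label{eq:b}
|b_1|^2+|b_2|^2\le|\beta_1|^2+|\beta_2|^2+2\Delta=|z|^2(g_1^2+g_2^2+g_4^2+\dots+g_7^2).
\end{equation}

The next lemma is where the threshold $\mu_n|z|^2=1$ comes from.

\begin{lemma}\label{L.Key}
For every complex $2\times2$ matrix $\Phi$ and every $\nu>0$ there are numbers $L_d\ge0$, $d\ge2$, with the following properties.
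\begin{itemize}
\item[(i)] $|P_d(\Phi)|\le L_d^d$, and $|S|^k\le eL_d^k$ for $0\le k\le d-2$.
\item[(ii)] If $(w_d)$ is a finitely supported probability vector with $\sum w_d(d-1)\le\nu$, then
$$\prod_dL_d^{2w_d}\le|a|^2+\nu|b_1|^2+\nu|b_2|^2+\nu^2|c|^2=:\|\Phi\|_\nu^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
The computation above, with $G=0$, shows that $P_d(\Phi)=\langle(a+b_1p+b_2p'+cpp')^d\rangle$ for every $\Phi$. Since $\langle p^k\rangle=1-k$, this reads
\begin{equation}\label{eq:tensor}
P_d(\Phi)={\bf v}^T\Phi^{\otimes d}{\bf v},\qquad {\bf v}_\epsilon=1-(\epsilon_1+\dots+\epsilon_d),\quad\epsilon\in\{0,1\}^d .
\end{equation}

Suppose first that $\Phi$ is Hermitian and positive semidefinite. Then $a,c,s$ are real, $S\ge0$, $q=|b_1+c|^2\ge0$, and $P_d(\Phi)\ge0$ by \eqref{eq:tensor}. Consider the nondecreasing affine function
$$\ell(d)=a^2-s^2+2(d-1)q .$$
If $S>0$, put $\delta=((d-1)q-Ss)/S^2$. Then
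$$P_d(\Phi)=S^d(1+d\delta),\qquad \ell(d)=S^2(1+2\delta).$$
We have $1+d\delta\ge0$, and Bernoulli's inequality gives $(1+d\delta)^{2/d}\le1+2\delta$ because $d\ge2$. Therefore
$$P_d(\Phi)\le\ell(d)^{d/2},\qquad \ell(d)\ge(1-2/d)S^2 .$$
Both bounds extend to $S=0$ by continuity. As $(1-2/d)^{-(d-2)/2}\le e$ for $d>2$, part (i) holds with $L_d=\ell(d)^{1/2}$. For (ii), the inequality of arithmetic and geometric means gives
$$\prod_d\ell(d)^{w_d}\le\ell(\nu+1)=a^2+2\nu|b_1|^2+\nu^2c^2-(s-\nu c)^2\le\|\Phi\|_\nu^2 .$$

For general $\Phi$, note that $\|\Phi\|_\nu$ is the Hilbert--Schmidt norm of $\operatorname{diag}(1,\sqrt\nu)\,\Phi\operatorname{diag}(1,\sqrt\nu)$. The singular value decomposition of this matrix gives a factorization $\Phi=XY^*$ such that $\Phi_1=XX^*$ and $\Phi_2=YY^*$ satisfy $\|\Phi_1\|_\nu=\|\Phi_2\|_\nu=\|\Phi\|_\nu$. By \eqref{eq:tensor} and the Cauchy--Schwarz inequality,
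$$|P_d(\Phi)|^2\le P_d(\Phi_1)P_d(\Phi_2).$$
Likewise $|S(\Phi)|^2\le S(\Phi_1)S(\Phi_2)$, since $S=(1,1)\Phi(1,1)^T$. So we can take $L_d=(L_d(\Phi_1)L_d(\Phi_2))^{1/2}$.
\end{proof}

Call a node {\em unbalanced} if $Y_v$ has odd degree in the generators $\phi,\bar\phi$. Put $\delta_v=d_v|z|/\sqrt m$. Since $\sum d_v^2\le2\mu_nm$, we have $\delta_v\le\sqrt2$ whenever $\mu_n|z|^2\le1$.

\begin{lemma}\label{L.Marking}
For each $\theta<1$ there is a constant $H$ such that, if $m\ge H$ and $0<\mu_n|z|^2\le\theta$, every marking with at most four extra marks satisfies
$$|V|\le Hm^{-|J|}\prod_{v\ \rm unbalanced}\delta_v .$$
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\theta$. The integrand in \eqref{eq:exact} is homogeneous of degree $m-2|J|$ in $g$. Its radial part contributes
\begin{equation}\label{eq:radial}
\frac{E|g|^{m-2|J|}}{(m-1)!!}=\frac{2^{m/2-|J|}\,(m/2-|J|+3)!}{6\,(m-1)!!}=O\big(m^{7/2-|J|}\big).
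\end{equation}
It remains to average over the sphere $|g|=1$. Let $t^2=1-g_0^2$ with $t\ge0$, let $\theta'=(1+\theta)/2$, and apply Lemma~\ref{L.Key} to $\Phi(g)$ with $\nu=\theta'/|z|^2$. By \eqref{eq:b},
$$\|\Phi\|_\nu^2\le1-(1-\theta')t^2 .$$

An unmarked node contributes at most $L_{d_v}^{k_v}$, where $k_v=d_v$. At a marked node we expand $(S+U)^{d_v-j_v}$. The coefficients of $U$ are $O(|z|t)$, so
$$\big|\langle Y_vF_v^{d_v-j_v}\rangle\big|\le O(1)\sum_{i=0}^{\min(2,\,d_v-j_v)}(\delta_v\sqrt m\,t)^i\,|S|^{d_v-j_v-i}.$$
The term $i=0$ is absent if $v$ is unbalanced, because then $\langle Y_v\rangle=0$. Put $k_v=\max(d_v-10,0)$ at marked nodes. Since $|S|\le2$ and $j_v\le8$, Lemma~\ref{L.Key}(i) bounds the sum by $O(1)(1+\sqrt m\,t)^2L_{d_v}^{k_v}$, with an additional factor $\delta_v$ if $v$ is unbalanced.

At most $12$ nodes are marked, so $\sum k_v\ge m-120$. For large $m$,
$$\frac{\sum k_v(d_v-1)}{\sum k_v}\le\frac{\mu_nm}{m-120}\le\nu .$$
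By Lemma~\ref{L.Key}(ii), the integrand is thus at most
$$O(1)\,(1+\sqrt m\,t)^{24}\big(1-(1-\theta')t^2\big)^{(m-120)/2}\prod_{v\ \rm unbalanced}\delta_v .$$
On the unit sphere of $\mathbb R^8$ the set $\{t\le x\}$ has measure $O(x^7)$. The factors that depend on $t$ therefore have average $O(m^{-7/2})$. Multiplying by \eqref{eq:radial} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Undirected}]
Since $|z|\le1$ and $f(0)=1$, we may assume that $m$ is large and $z\ne0$. In a marking with $V\ne0$, each marked node has at least two marked stubs. For $j\ge2$ we have $\sum_vd_v^j\le(2\mu_nm)^{j/2}$, so there are $O((\mu_nm)^{|J|})$ such markings with a given $J$. Now \eqref{eq:exact} and Lemma~\ref{L.Marking} give
$$E|f(z)|^2\le O(1)\prod_{j=1}^4(1+\mu_n|\zeta_j|)=O(1)\,(1+\mu_n|z|)^2(1+\mu_n|z|^3)^2,$$
and $\mu_n|z|^3\le1$.
\end{proof}

\section{The spectral gap}\label{S.Gap}

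\subsection{Main results}

\begin{theo}\label{T.Main}
Let $B$ be the non-backtracking matrix of the undirected configuration model with degrees $d_v\ge2$.
\begin{itemize}
\item[(a)] There is an absolute constant $H$ such that, for every degree sequence and every $x>0$,
$$P\left(|\lambda_1-\mu_n|+|\lambda_2|>x\sqrt{\mu_n}\right)\le H/x^2 .$$
\item[(b)] If $\max_vd_v^2=o(\sum_vd_v^2)$, then $\lambda_1/\mu_n\to1$ in probability, and for every $\varepsilon>0$,
$$P\left(|\lambda_2|\le(1+\varepsilon)\sqrt{\mu_n}\right)\to1 .$$
\end{itemize}
\end{theo}

\begin{theo}\label{T.Directed}
In the directed configuration model, suppose that $\max_v|C_v|$ and $m^{-1}\sum_vN_vD_v|C_v|$ are bounded, and that
$$N_{\max}\,\Delta_n=o(m),\qquad\text{where }N_{\max}=\max_vN_v,\quad\Delta_n=\max\{1,\max_v|C_v|D_v\}.$$
Let $r_n=\max\{\rho_n,\max_v|C_v|\}$. For every $\varepsilon>0$, with probability tending to one,
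$$|\lambda_2|\le r_n+\varepsilon\qquad\text{and}\qquad|\lambda_1|\le\max\{|\mu_n|,r_n\}+\varepsilon .$$
If $\liminf(|\mu_n|-r_n)>0$, then $\lambda_1-\mu_n\to0$ in probability.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{T.Main}(a)]
We may assume $m\ge4$. Write $\mu=\mu_n$ and $f(z)=1-z\Tr B+\sum_{k\ge2}c_kz^k$. The number $L=\frac12\Tr B$ of loops satisfies
$$E[L]=\frac{\mu m}{2(m-1)},\qquad E[L(L-1)]\le\frac{(\mu m/2)^2}{(m-1)(m-3)}.$$
Since $1\le\mu\le m$, it follows that $E(\Tr B-\mu)^2=O(\mu)$. Proposition~\ref{P.Undirected} on the circle $|z|=1/(2\sqrt\mu)$ gives $\|c_k\|_{L^2}=O(\sqrt\mu\,(2\sqrt\mu)^k)$. Hence
$$Y=\mu^{-1/2}\Big(|\Tr B-\mu|+16\sum_{k\ge2}|c_k|(4\sqrt\mu)^{-k}\Big)$$
has second moment bounded by an absolute constant. For $|\lambda|\ge4\sqrt\mu$,
\begin{equation}\label{eq:Rouche}
|\lambda f(1/\lambda)-(\lambda-\mu)|\le Y\sqrt\mu\,\max\{1,\mu/|\lambda|\}.
\end{equation}

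Let $y\ge4$ and suppose that $Y<y/2$. If $\mu\le4y^2$, then \eqref{eq:Rouche} excludes eigenvalues with $|\lambda|\ge4y\sqrt\mu$. If $\mu>4y^2$, then the right side of \eqref{eq:Rouche} is less than $\mu/2$ for $|\lambda|\ge y\sqrt\mu$, while $|\lambda-\mu|>\mu/2$ for $|\lambda|=y\sqrt\mu$. Rouch\'e's theorem for $f(z)$ and $1-\mu z$ shows that exactly one eigenvalue lies outside this circle. By \eqref{eq:Rouche} it exceeds $\mu/2$, and so it is within $2Y\sqrt\mu$ of $\mu$. In both cases $|\lambda_1-\mu|+|\lambda_2|\le8y\sqrt\mu$. Markov's inequality for $Y^2$ finishes the proof.
\end{proof}

\subsection{The limit of the characteristic polynomial}\label{S.Limit}

We prove the remaining statements together. In the directed model put $\tau_n=\mu_n$. In the undirected model, for this subsection and Section~\ref{S.ProofTraces} only, change all weights to $\mu_n^{-1/2}$, where $\mu_n$ keeps its original value, and put $\tau_n=\sqrt{\mu_n}$ and $r_n=1$. In both models $\tau_n=\bu^TM\bu$, and
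\begin{equation}\label{eq:powers}
\frac1m\sum_vK_v|C_v|^l\le r_n^l,\qquad l\ge2 .
\end{equation}
Let $B_0=(\Pi-\bu\bu^T)M$. The next lemma is proved in Section~\ref{S.ProofTraces}.

\begin{lemma}\label{L.Traces}
Under the hypotheses of Theorem~\ref{T.Main}(b) or of Theorem~\ref{T.Directed}, for each fixed $k\ge1$,
$$E(\Tr B_0^k)^2\le3k^2r_n^{2k}+o(1),\qquad E(\bu^TMB_0^k\bu)^2=o(1+\tau_n^2).$$
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{T.Main}(b) and \ref{T.Directed}]
It suffices to argue along subsequences on which $r_n\to r$ and $(1,\tau_n)/(1+|\tau_n|)\to(a,b)\ne(0,0)$. Let $\mathbb D=\{z:r|z|<1\}$.

The functions $f/(1+|\tau_n|)$ have second moments that are bounded on each compact subset of $\mathbb D$ for large $n$. In the undirected model this is Proposition~\ref{P.Undirected}. In the directed model it is Proposition~\ref{P.Directed} with $T=zM$, because $\|M\|_{HS}^2=m\rho_n^2$ and
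$$\|M\bu\|_2^2\,\|M^T\bu\|_2^2=\frac{\sum N_vD_v^2C_v^2}{m}\cdot\frac{\sum N_v^2D_vC_v^2}{m}=O(\Delta_nN_{\max})=o(m).$$
By Cauchy's formula and Montel's theorem, these functions are tight for locally uniform convergence in $\mathbb D$. Along a further subsequence they converge in distribution to some $f_\infty$, jointly with $\Tr B_0^k\Rightarrow t_k$ for all $k$. Lemma~\ref{L.Traces} gives $Et_k^2\le3k^2r^{2k}$, so $\sum t_kz^k/k$ almost surely converges in $\mathbb D$.

Since $B=B_0+\bu\bu^TM$, we have the identity of power series
$$f(z)=\exp\Big(-\sum_{k\ge1}\frac{z^k}{k}\Tr B_0^k\Big)\Big(1-\tau_nz-\sum_{k\ge1}z^{k+1}\bu^TMB_0^k\bu\Big).$$
Passing to the limit in each Taylor coefficient, and using Lemma~\ref{L.Traces} again, we obtain
\begin{equation}\label{eq:limit}
f_\infty(z)=(a-bz)\exp\Big(-\sum_{k\ge1}t_kz^k/k\Big),\qquad z\in\mathbb D .
\end{equation}
The only possible zero of $f_\infty$ in $\mathbb D$ is a simple zero at $a/b=\lim1/\tau_n$. The zeros of $f$ are the reciprocals of the nonzero eigenvalues. Skorokhod's representation and Hurwitz's theorem therefore give Theorem~\ref{T.Directed} and the bound on $\lambda_2$ in Theorem~\ref{T.Main}(b).

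In the undirected model they also give $\lambda_1/\mu_n\to1$, in the original scale, when $\mu_n$ has a finite limit. If that limit is $1$, we use in addition that $\lambda_1\ge1$, which holds because every walk can be continued. When $\mu_n\to\infty$ the convergence follows from part (a).
\end{proof}

\subsection{Examples}\label{S.Examples}

{\em Simple graphs.} If $\mu_n$ is bounded, the undirected model is simple with probability bounded away from zero \cite{Jan}. So Theorem~\ref{T.Main}(b) holds for the uniform simple graph with the given degrees. When $d_v=d\ge3$, each adjacency eigenvalue $x$ yields two eigenvalues of $B$, the roots of $\lambda^2-x\lambda+d-1$. Hence all adjacency eigenvalues but one satisfy $|x|\le2\sqrt{d-1}+o(1)$, which is Friedman's theorem.

{\em Power laws.} For i.i.d.\ degrees with $P(d_v>x)\asymp x^{-\alpha}$, part (b) applies when $\alpha\ge2$. When $1<\alpha<2$ it applies after truncating the degrees at any level $o(n^{1/\alpha})$, and part (a) applies without truncation.

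{\em A dominant hub.} The condition in part (b) cannot be dropped. Let one node have degree about $\sqrt n$ and the others degree $3$. Then $\mu_n$ is bounded. For each $j$, the hub has at least $j$ loops with probability bounded away from zero, and in that case $\lambda_1\ge2j-1$.

{\em Nodes of degree one.} Deleting leaves does not change the nonzero eigenvalues of $B$, and given its degrees the $2$-core is again a configuration model. So Theorem~\ref{T.Main} can be applied conditionally to the core. Suppose that the degree distribution converges with its second moment and that $\mu_n\to\mu>1$. Let $p$ be the survival probability of the limiting branching process started from one stub. The core has $(p^2+o(1))m$ stubs \cite{JL}. By local convergence and uniform integrability, it then retains a fraction $p^2+o(1)$ of the passages. Thus \eqref{eq:goal} holds with the same $\mu$.

{\em The Google matrix.} Take $C_v=1/D_v$ with $D_v\ge\delta\ge2$. Then $\mu_n=1$ and $\rho_n^2=m^{-1}\sum N_v/D_v\le1/\delta$. Theorem~\ref{T.Directed} gives the bound $\max\{\rho_n,1/\delta\}+o(1)$ of \cite{Cos1} under the single condition $N_{\max}=o(m)$. Damping multiplies the nontrivial eigenvalues by $c$.

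\section{The rank of a randomly chosen node}\label{S.Rank}

\subsection{Convergence to the solution of a fixed-point equation}

In this section $C_v\equiv1$, and both models are treated together. Let $d_1$ denote the Kantorovich--Rubinstein distance and let $D_{\max}=\max_vD_v$.

\begin{assum}\label{A}
The empirical distribution of $(N_v,D_v)$ converges in $d_1$ to that of a vector $(\mathcal N,\mathcal D)$ with $E[\mathcal N]>0$. Moreover $\mu_n\to\mu\in(1,\infty)$, and for some $0<\eta<1$,
$$\sum_vK_v(N_v+D_v)^\eta=O(n),\qquad N_{\max}D_{\max}\le n^{1-\eta}.$$
\end{assum}

For i.i.d.\ power law degrees, the last two bounds hold with high probability if $\alpha>2$ in the undirected model. In the directed model with independent in- and out-degrees of tail indices $\alpha$ and $\beta$, they hold if $1/\alpha+1/\beta<1$.

Let $\xi$ be the number of ways to continue a walk backwards. Thus $P(\xi=k)$ equals $E[\mathcal D1(\mathcal N=k)]/E[\mathcal D]$ in the directed model and $E[\mathcal D1(\mathcal D=k+1)]/E[\mathcal D]$ in the undirected one, and $E[\xi]=\mu$. Let $\mathcal W$ be the martingale limit of the branching process with offspring $\xi$. It has mean one and is an endogenous solution of the SFPE
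$$\mathcal W\stackrel{d}{=}\frac1\mu\sum_{i=1}^{\xi}\mathcal W_i .$$
Here and below the $\mathcal W_i$ are i.i.d.\ copies of $\mathcal W$, independent of the number of terms.

\begin{theo}\label{T.Rank}
Under Assumption~\ref{A}, the empirical distribution of $R_1,\dots,R_n$ converges in $d_1$, in probability, to the distribution of
$$\mathcal R^*=\frac1{E[\mathcal N]}\sum_{i=1}^{\mathcal N}\mathcal W_i .$$
\end{theo}

We need two lemmas, which are proved in Sections~\ref{S.ProofResolvent} and \ref{S.ProofGrowth}. Both use Assumption~\ref{A}.

\begin{lemma}\label{L.Resolvent}
The series $f_v(z)=f(z)\sum_{k\ge0}X_k(v)z^k$ are polynomials. For each $0<r<\mu^{-1/2}$, uniformly on $|z|=r$,
$$\frac1n\sum_vE|f_v(z)|=O\big(\sqrt{N_{\max}}\big),\qquad E\Big|\frac1n\sum_vf_v(z)\Big|=O(1).$$
\end{lemma}

\begin{lemma}\label{L.Growth}
Let $v$ be a uniform node, and let $k=k_n\to\infty$ satisfy $\mu_n^kD_{\max}=O(n^{1-\eta/3})$. Then $X_k(v)/\mu_n^k-X_j(v)/\mu^j\to0$ in probability, as $n\to\infty$ and then $j\to\infty$.
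\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T.Rank}]
Fix $r\in(\mu^{-1},\mu^{-1/2})$. By \eqref{eq:limit}, with probability tending to one the only zero of $f$ in $|z|\le r$ is a simple zero at $1/\lambda_1$. Moreover $1/\min_{|z|=r}|f(z)|$ is tight. The residue theorem for $z^{-k-1}f_v(z)/f(z)$ and Lemma~\ref{L.Resolvent} give numbers $a_v$ such that, uniformly in $k$,
\begin{equation}\label{eq:power}
\frac1n\sum_v|X_k(v)-a_v\lambda_1^k|=O_P\big(\sqrt{N_{\max}}\,r^{-k}\big),\qquad\frac1n\sum_vX_k(v)=\bar a\lambda_1^k+O_P(r^{-k}),
\end{equation}
where $\bar a=n^{-1}\sum a_v$.

We first find $\bar a$. For fixed $k\ge1$ we have $\sum_vX_k(v)=m\,\bu^TB^{k-1}\bu$. Expand $B=B_0+\bu\bu^TM$ and use $\bu^TB_0=0$. Lemma~\ref{L.Traces} then shows that $n^{-1}\sum_vX_k(v)\to E[\mathcal N]\mu^{k-1}$ in probability. Taking $k$ large in \eqref{eq:power} gives $\bar a\to E[\mathcal N]/\mu$. In particular, $R_v=a_v/\bar a$ for all $v$ with probability tending to one.

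Next, let $k$ and $k'$ be the least integers with
$$\mu_n^k\ge N_{\max}n^{\eta/3},\qquad\mu_n^{k'}\ge N_{\max}n^{2\eta/3}.$$
Both satisfy the condition of Lemma~\ref{L.Growth}. Choose $r$ so close to $\mu^{-1/2}$ that $(r\sqrt{\mu_n})^{-k'}\le n^{\eta/12}$ for large $n$. Then the first error in \eqref{eq:power} is $o_P(\mu_n^k)$, and the same holds for $k'$.

By local convergence in probability \cite{Hof}, for fixed $j$ the empirical distribution of $X_j(v)/\mu^j$ converges to that of the corresponding variable on the limiting tree. As $j\to\infty$, that variable converges to $\mathcal Z=\mu^{-1}\sum_{i\le\mathcal N}\mathcal W_i$. By Lemma~\ref{L.Growth}, the empirical distributions of
$$(\lambda_1/\mu_n)^ka_v\qquad\text{and}\qquad(\lambda_1/\mu_n)^{k'}a_v$$
therefore both converge in probability to the law of $\mathcal Z$. This law is not concentrated at zero, so $(\lambda_1/\mu_n)^{k'-k}\to1$. Since $k=O(k'-k)$, also $(\lambda_1/\mu_n)^k\to1$. Thus the empirical distribution of $a_v/\bar a$ converges weakly, in probability, to the law of $\mathcal R^*$. All these distributions are supported on $[0,\infty)$ and have mean one, so the convergence holds in $d_1$.
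\end{proof}

\subsection{Asymptotic behavior of the limit}

\begin{cor}\label{C.Tail}
Suppose that Assumption~\ref{A} holds and that $P(\mathcal N>x)$ is regularly varying with index $-\alpha$.
\begin{itemize}
\item In the directed model, if $\mathcal N$ and $\mathcal D$ are independent and $\alpha>1$, then
$$P(\mathcal R^*>x)\sim\frac{P(\mathcal N>x)}{\mu^\alpha-\mu},\qquad x\to\infty.$$
\item In the undirected model, if $\alpha>2$, then
$$P(\mathcal R^*>x)\sim\frac{\alpha\,(E[\mathcal D])^{1-\alpha}}{(\alpha-1)(\mu^{\alpha-1}-\mu)}\;xP(\mathcal D>x),\qquad x\to\infty .$$
\end{itemize}
\end{cor}

\begin{proof}
If $P(\xi>x)$ is regularly varying with index $-a<-1$, then $P(\mathcal W>x)\sim P(\xi>x)/(\mu^a-\mu)$ \cite{BD,DM}. In the first case $\xi$ has the law of $\mathcal N$, so $\mathcal R^*$ has the law of $\mathcal W$.

In the second case Karamata's theorem gives $P(\xi>x)\sim\alpha xP(\mathcal D>x)/((\alpha-1)E[\mathcal D])$. The number of terms in $\mathcal R^*$ thus has a finite mean and a tail that is negligible compared with that of $\mathcal W$. Under these conditions \cite[Lemma 3.7]{JM} gives $P(\mathcal R^*>x)\sim E[\mathcal D]P(\mathcal W>xE[\mathcal D])$.
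\end{proof}

So the power law hypothesis holds for eigenvector centrality with independent in- and out-degrees. It fails for non-backtracking centrality, whose tail index is $\alpha-1$. The reason is that a hub passes a fixed fraction of its score to each of its many neighbors, whereas PageRank divides the score among them.

\section{Proofs}\label{S.Proofs}

\subsection{Proof of the trace estimates}\label{S.ProofTraces}

\begin{proof}[Proof of Lemma~\ref{L.Traces}]
Constants may depend on $k$. We begin with a bound on products of centered entries, a version for fixed length of an estimate in \cite{Bor}.

Consider a bounded number of factors $\Pi_{eh}-1/m$ that involve $l$ distinct pairs of stubs. Pairs are unordered in the undirected model. Call a pair {\em lonely} if it consists of two distinct stubs, is used once, and shares no stub with another pair. If $a$ pairs are lonely, then
\begin{equation}\label{eq:centered}
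E\prod(\Pi_{eh}-1/m)=O(m^{-l-a/2}).
\end{equation}
To see this, write the probability that $j$ given disjoint pairs are formed as $m^{-j}\psi(j)$. Here $\psi(j)$ is $\prod_{i=0}^{j-1}(1-i/m)^{-1}$ in the directed model and $\prod_{i=0}^{j-1}(1-(2i+1)/m)^{-1}$ in the undirected one. The coefficient of $m^{-i}$ in $\psi(j)$ is a polynomial in $j$ of degree at most $2i$. So the $a$th finite difference of $\psi$ is $O(m^{-a/2})$. Each power of $\Pi_{eh}-1/m$ has the form $O(1/m)+O(1)\Pi_{eh}$. Expand the pairs that are not lonely in this way. The expectation of each resulting term is either zero or $O(m^{-l})$ times an $a$th difference of $\psi$, which proves \eqref{eq:centered}. If the pairs consist of $2l$ distinct stubs and each pair is used at least twice, the same expansion gives $(1+o(1))m^{-l}$.

\medskip
{\em Closed sequences.} The trace $\Tr B_0^k$ is a sum over cyclic sequences of $k$ passages. Each passage gives a factor $C_v$, and each two consecutive passages give a centered entry. Expand the square, and group the terms by the {\em pattern} of coincidences among their stubs and among their nodes. There are boundedly many patterns.

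Assign a size $x$ to each inbound stub, a size $y$ to each outbound stub, and a size $\kappa$ to each use of a passage, as follows:
$$\begin{array}{lll}
\text{undirected:}& x=y=(\sum_vd_v^2)^{1/2},&\kappa=\mu_n^{-1/2};\\[2pt]
\text{directed:}& x=(mN_{\max}/\Delta_n)^{1/2},\quad y=m/x,&\kappa=1 .
\end{array}$$
In the undirected model each stub is counted once, and the hypothesis gives $\mu_n\le\max d_v=o(m)$. In both models
\begin{equation}\label{eq:sizes}
x,y\to\infty,\qquad x,y=o(m),\qquad xy\kappa^2=O(m),\qquad xy\kappa=o(m^{3/2}).
\end{equation}

Each node of a pattern has at least two distinct stubs. Sum the absolute weights of its passages over the choices of the node and its stubs. The result is at most a constant times the product of the corresponding sizes, and it is of smaller order if the node has more than two stubs. In the undirected model this holds because $\sum d_v^j\le x^2(\max d_v)^{j-2}$. In the directed model, a node with $i$ inbound and $j$ outbound stubs is used at least $j$ times. Its sum is therefore at most a constant times
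$$\sum_vN_v^i(|C_v|D_v)^j=O\big(xy\,N_{\max}^{i-1}\Delta_n^{j-1}\big),$$
where $N_{\max}=o(x)$ and $\Delta_n=o(y)$.

There are as many uses of pairs as of passages, so we may move the factors $\kappa$ to the pairs. Consider the graph whose vertices are the stubs of the pattern and whose edges are its pairs. By \eqref{eq:centered}, each component contributes the sizes of its stubs, $1/m$ for each pair, $\kappa$ for each use of a pair, and $m^{-1/2}$ if it is a lonely pair. By \eqref{eq:sizes}:
\begin{itemize}\itemsep0pt
\item one pair of distinct stubs used at least twice contributes at most $xy\kappa^2/m=O(1)$;
\item a lonely pair contributes $xy\kappa/m^{3/2}=o(1)$;
\item a single stub paired with itself contributes at most $x/m=o(1)$;
\item any other component has at least two pairs and contributes $O(\max(x,y)/m)=o(1)$.
\end{itemize}

Hence a pattern contributes $o(1)$ unless every node has two stubs and every component is of the first kind. Such a pattern consists of one or two disjoint cycles, each traversed at least twice in total. By \eqref{eq:powers} it contributes at most $(1+o(1))r_n^{2k}$. A pattern with two cycles is determined by their lengths. A pattern with one cycle is determined by its length and by the relative starting point and direction of the two sequences. There are thus at most $k^2+2k^2$ such patterns, which proves the first bound.

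\medskip
{\em Open sequences.} The quantity $m\,\bu^TMB_0^k\bu$ is a sum over sequences of $k+1$ passages joined by $k$ centered entries. We bound its square in the same way. There are now two further factors $\kappa$, and up to four end stubs that belong to no pair. Each pattern therefore contributes $O((xy\kappa/m)^2)=O(1+\tau_n^2)$ to $E(\bu^TMB_0^k\bu)^2$.

The contribution is of smaller order unless the four end stubs are distinct and belong to no pair, every node has two stubs, and every pair is used at least twice. These conditions are incompatible. If the first pair is used twice, then the first node occurs in a second passage. That passage consists of the same two stubs, so the initial end stub occurs twice. This proves the second bound.
\end{proof}

\subsection{Proof of the resolvent estimates}\label{S.ProofResolvent}

\begin{proof}[Proof of Lemma~\ref{L.Resolvent}]
Note that $m\asymp n$. Consider first the directed model. Since $\one^T\Pi=\one^T$,
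$$\sum_kX_k(v)z^k=1+z\sum_h\one^T(I-zM\Pi)^{-1}{\bf e}_h,$$
where $h$ runs over the inbound stubs of $v$ and ${\bf e}_h$ is a coordinate vector. For any vector ${\bf w}$, the matrix determinant lemma gives
$$f(z)\,\one^T(I-zM\Pi)^{-1}{\bf w}=f(z)-\det(I-\Pi T),\qquad T=zM+{\bf w}\one^T .$$
Apply Proposition~\ref{P.Directed} to $T$. The parameter $\sigma$ does not depend on ${\bf w}$, and $\|{\bf y}\|_2^2=O(N_{\max})$. For ${\bf w}={\bf e}_h$ we have $\tau=O(1)$ and $\|{\bf x}\|_2^2=O(m)$, which gives the first estimate. For ${\bf w}=\one/m$ we have $\tau=O(1)$ and $\|{\bf x}\|_2^2=O(D_{\max})$, which gives the second.

In the undirected model, \eqref{eq:product} gives $f_v(z)=\sum_w\langle\bar\phi_v\phi_w\prod\Gamma_z\rangle$. So $E[f_v(z)\overline{f_{v'}(z)}]$ has the expansion \eqref{eq:exact} with the extra marks $\bar\phi_v,\phi_w,\bar\chi_{v'},\chi_{w'}$, summed over $w$ and $w'$. Consider a marked node with $i$ extra marks and $j$ marked stubs, where $i+j\ge2$. The number of ways to choose it and its stubs is at most
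\begin{equation}\label{eq:choices}
\sum_vd_v^j=O\big(m^{\max(1,\,j/2)}\big)=O\big(m^{(i+j)/2}\big).
\end{equation}
When $v$ and $v'$ are also summed, there are thus $O(m^{|J|+2})$ markings with $V\ne0$ and a given $J$. Lemma~\ref{L.Marking} gives $E|\sum_vf_v(z)|^2=O(m^2)$, which is the second estimate.

Now restrict the sum to $v'=v$. If $v$ has marks besides $\bar\phi_v$ and $\bar\chi_v$, then $i\ge2$ and $i+j\ge4$ at this node, and the last bound in \eqref{eq:choices} improves by a factor $m$. Otherwise $v$ is unbalanced. The total degree of all marks in $\phi,\bar\phi$ is even, so some other node is unbalanced too. Lemma~\ref{L.Marking} then supplies a factor $O(d_vD_{\max}/m)$, and the factor $d_v$ is absorbed in \eqref{eq:choices} because $\sum d_v=m$. Hence $\sum_vE|f_v(z)|^2=O(mD_{\max})$. The Cauchy--Schwarz inequality gives the first estimate.
\end{proof}

\subsection{Proof of the branching approximation}\label{S.ProofGrowth}

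\begin{proof}[Proof of Lemma~\ref{L.Growth}]
Note that $k=O(\log n)$. As in \cite{CLO}, we build a tree by sampling stubs with replacement. Its first generation consists of the inbound stubs of $v$. Each individual draws one of the $m$ outbound stubs uniformly, and its children are the inbound stubs that form a passage with the stub drawn.

Let $Z_j$ be the size of generation $j$, so that $E[Z_j]=(m/n)\mu_n^{j-1}$. The offspring law has a bounded moment of order $1+\eta$. By the von Bahr--Esseen inequality, $E|Z_{j+1}-\mu_nZ_j|^{1+\eta}=O(\mu_n^j)$. Hence the martingales $Z_j/\mu_n^j$ are uniformly integrable and Cauchy in $L^1$, uniformly in large $n$.

We reveal the pairing along the tree in breadth-first order. At the start, $v$ is the only node found and its inbound stubs are {\em live}. If a live individual draws a stub of a new node, the two stubs are paired and the children become live. Any other draw by a live individual is a {\em collision}. In that case the two stubs are paired if this is possible, and all descendants of the individual are discarded. If the stub drawn is itself a live individual waiting for its turn, it is discarded with its descendants. Each partner that is revealed is uniform among the available stubs, so this is a valid partial construction of the graph. The remaining individuals of generation $k$ give distinct walks with $k$ edges that end at $v$.

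Fix $H$. Except with probability $O(1/H)$, the first $k$ generations contain at most $H\mu_n^k$ individuals. As long as no more than this number have been produced, the nodes found have $O(H\mu_n^kD_{\max})$ outbound stubs and passages in total. For each draw, both the probability of a collision and the expected number of children produced by a collision are then $O(Hn^{-\eta/3})$. So a draw in generation $j$ discards on average $O(Hn^{-\eta/3}\mu_n^{k-j})$ individuals of generation $k$. Summing over the draws gives $O(Hkn^{-\eta/3}\mu_n^k)$. Therefore
\begin{equation}\label{eq:lower}
X_k(v)\ge Z_k-o_P(\mu_n^k).
\end{equation}
For fixed $j$, the first $j$ generations have no collision with probability tending to one, and then $X_j(v)=Z_j$.

Let $X'_j$ count the walks with $j$ edges that end at $v$ and repeat no node. Summing over the two end stubs and the $j-1$ passages gives, for $1\le j\le k$,
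$$E[X'_j]\le\frac{m^2(\mu_nm)^{j-1}}{n(m-2k)^j}=(1+o(1))E[Z_j].$$
Follow a walk backwards from $v$ until it first repeats a node. Given the preceding edges, the last inbound stub is paired with a stub of an earlier node with probability at most $kD_{\max}/(m-2k)$. The same count then shows that
$$P\big(X_k(v)\ne X'_k\big)=O\big(k\mu_n^kD_{\max}/m\big)=o(1).$$

By \eqref{eq:lower} and uniform integrability, the negative part of $(X'_k-Z_k)/\mu_n^k$ tends to zero in $L^1$. The mean of this variable is at most $o(1)$, so the variable itself tends to zero in $L^1$. The Cauchy property of $Z_j/\mu_n^j$ now gives the lemma.
\end{proof}

\begin{thebibliography}{99}\small\itemsep0pt

\bibitem{Bass} H. Bass. The Ihara--Selberg zeta function of a tree lattice. {\em Internat. J. Math.} 3, 1992.

\bibitem{BD} N. H. Bingham and R. A. Doney. Asymptotic properties of supercritical branching processes I: The Galton--Watson process. {\em Adv. Appl. Probab.} 6, 1974.

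\bibitem{Bor} C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. {\em Probab. Theory Related Fields} 182, 2022.

\bibitem{BLM} C. Bordenave, M. Lelarge and L. Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. {\em Ann. Probab.} 46, 2018.

\bibitem{BZ} C. Bordenave and Y. Zhu. A second eigenvalue lower bound for the directed configuration model. arXiv:2611.07104, 2026.

\bibitem{CCPQ} X. S. Cai, P. Caputo, G. Perarnau and M. Quattropani. Rankings in directed configuration models with heavy tailed in-degrees. {\em Ann. Appl. Probab.} 33, 2023.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026, 2024.

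\bibitem{CLO} N. Chen, N. Litvak and M. Olvera-Cravioto. Ranking algorithms on directed configuration networks. arXiv:1409.7443, 2014.

\bibitem{CC} V. Y. Chernyak and M. Chertkov. Fermions and loops on graphs I: Loop calculus for determinants. {\em J. Stat. Mech.}, 2008.

\bibitem{Cos1} S. Coste. The spectral gap of sparse random digraphs. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{Cos2} S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. {\em Electron. J. Probab.} 28, 2023.

\bibitem{CLZ} S. Coste, G. Lambert and Y. Zhu. The characteristic polynomial of sums of random permutations and regular digraphs. {\em Int. Math. Res. Not.}, 2024.

\bibitem{DM} A. De Meyer. On a theorem of Bingham and Doney. {\em J. Appl. Probab.} 19, 1982.

\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\em Mem. Amer. Math. Soc.} 195, 2008.

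\bibitem{GHL} A. Garavaglia, R. van der Hofstad and N. Litvak. Local weak convergence for PageRank. {\em Ann. Appl. Probab.} 30, 2020.

\bibitem{GLM} L. Gulikers, M. Lelarge and L. Massouli\'e. Non-backtracking spectrum of degree-corrected stochastic block models. {\em Proc. ITCS}, 2017.

\bibitem{HPS} C. Hall, D. Puder and W. F. Sawin. Ramanujan coverings of graphs. {\em Adv. Math.} 323, 2018.

\bibitem{Hof} R. van der Hofstad. {\em Random Graphs and Complex Networks}, Volume 2. Cambridge University Press, 2024.

\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263, 2024.

\bibitem{Jan} S. Janson. The probability that a random multigraph is simple. {\em Combin. Probab. Comput.} 18, 2009.

\bibitem{JL} S. Janson and M. J. Luczak. A simple solution to the $k$-core problem. {\em Random Structures Algorithms} 30, 2007.

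\bibitem{JM} A. H. Jessen and T. Mikosch. Regularly varying functions. {\em Publ. Inst. Math. (Beograd)} 80, 2006.

\bibitem{Krz} F. Krzakala, C. Moore, E. Mossel, J. Neeman, A. Sly, L. Zdeborov\'a and P. Zhang. Spectral redemption in clustering sparse networks. {\em Proc. Natl. Acad. Sci. USA} 110, 2013.

\bibitem{LWY} M. Louvaris, D. T. Wise and G. Yehuda. Density of growth-rates of subgroups of a free group and the non-backtracking spectrum of the configuration model. Preprint, 2024.

\bibitem{MZN} T. Martin, X. Zhang and M. E. J. Newman. Localization and centrality in networks. {\em Phys. Rev. E} 90, 2014.

\bibitem{MF} A. D. Mirlin and Y. V. Fyodorov. Universality of level correlation function of sparse random matrices. {\em J. Phys. A} 24, 1991.

\bibitem{MR} S. Mohanty and A. Rajaraman. Eigenvalue bounds for random matrices via zerofreeness. Preprint, 2025.

\bibitem{NM} I. Neri and F. L. Metz. Linear stability analysis of large dynamical systems on random directed graphs. {\em Phys. Rev. Research} 2, 2020.

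\bibitem{OC} M. Olvera-Cravioto. PageRank's behavior under degree correlations. {\em Ann. Appl. Probab.} 31, 2021.

\bibitem{ST} H. M. Stark and A. A. Terras. Zeta functions of finite graphs and coverings. {\em Adv. Math.} 121, 1996.

\bibitem{SM} L. Stephan and L. Massouli\'e. Non-backtracking spectra of weighted inhomogeneous random graphs. {\em Math. Stat. Learn.} 5, 2022.

\end{thebibliography}

\end{document}
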